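\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\st}{\operatorname{st}}

\title[Stably ribbon surface-knots]{The peripheral groups of ribbon surface-knots and of stably ribbon surface-knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $g\geqq 2$ we construct an oriented surface-knot of genus $g$ in the 4--sphere which becomes ribbon after $g-1$ trivial 1--handles are added, but not after fewer. Hence a stably ribbon surface-knot need not be ribbon, and neither need a connected summand of a ribbon surface-knot. The same examples show that the triple point number of orientable surface-knots is not additive under connected sum, and that the defect can be arbitrarily large. The proof rests on an estimate of the genus and the triple point number by the number of generators of the peripheral group. We also show that the number of trivial 1--handles needed gives a strictly graded structure on stably ribbon surface-knots.
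\end{abstract}

\maketitle

\section{The peripheral group of a surface-knot}\label{sec1}

By a \emph{surface-knot} we mean a closed connected oriented surface $F$ smoothly embedded in $S^4$, up to ambient isotopy. We write $g(F)$ for its genus, $E$ for its exterior, $G(F)=\pi_1(E)$ for its group and $\mu$ for a meridian. Let $P^+(F)$ be the image of $\pi_1(\partial E)$ in $G(F)$. The meridian is central in $P^+(F)$, and we call
\[P(F)=P^+(F)/\langle\mu\rangle\]
the \emph{peripheral group} of $F$. It is a quotient of $\pi_1(F)$. Since $\mu$ generates $H_1(E)\cong\Z$, it is isomorphic to $P^+(F)\cap[G(F),G(F)]$. The least number of generators of a group $P$ is denoted by $e(P)$.

All 1--handles on surfaces are assumed to respect orientations. A surface in $S^4$ is \emph{ribbon} if it is obtained by surgery along 1--handles from a trivial link of 2--spheres. Let $T_k$ be the unknotted surface of genus $k$. A surface-knot $F$ is \emph{stably ribbon} if $F\#T_k$ is ribbon for some $k$, and then the least such $k$ is denoted by $\st(F)$. The \emph{triple point number} $\tp(F)$ is the least number of triple points in a generic projection of $F$ to $\R^3$. It vanishes for ribbon surface-knots, and $\tp(F\#F')\leqq\tp(F)+\tp(F')$ (see \cite{CKS}). We consider the following two problems.

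\begin{Problem}\label{1.1}
Is every stably ribbon surface-knot ribbon? Is every connected summand of a ribbon surface-knot ribbon?
\end{Problem}

\begin{Problem}\label{1.2}
Does $\tp(F\#F')=\tp(F)+\tp(F')$ hold for all orientable surface-knots $F$ and $F'$?
\end{Problem}

Every surface-knot is unknotted by suitable 1--handles (Hosokawa and Kawauchi \cite{HK}), so the point of Problem \ref{1.1} is that the handles are trivial. An affirmative answer to it is asserted by Kawauchi in \cite{Ka2}, and our examples contradict that assertion. They have no bearing on the companion question whether stably unknotted surfaces are unknotted. Concerning Problem \ref{1.2}, Satoh \cite{Sa} showed that additivity fails when a summand may be non-orientable. To our knowledge the orientable case has been open. Quandle cocycle invariants \cite{CJKLS}, which are the usual source of lower bounds for $\tp$ (see Satoh and Shima \cite{SS}), are unchanged by trivial 1--handles, so they cannot detect our examples.

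Our method comes from Kawauchi's work \cite{Ka} on Alexander modules over $\Lambda=\Z[t,t^{-1}]$. There the genus of a ribbon surface-knot is bounded below by the number of generators of a finite module, whereas for a general surface-knot duality yields a bound with a factor $1/2$. Non-symmetric modules such as $\Lambda/(2t-1,5)$ play a central role, and prescribed modules are realized by running the Fox calculus backwards and applying Yajima's construction \cite{Ya}. We transfer this scheme from the Alexander module to the peripheral group, where the factor $1/2$ can be nearly attained by stably ribbon surface-knots.

Peripheral subgroups of knotted surfaces were studied by Litherland \cite{Lit} and by Kanenobu and Kazama \cite{KK}. The idea that a homomorphism from a surface group becomes standard after trivial handles are added appears in Livingston \cite{Liv} and in Dunfield and Thurston \cite{DT}. Three-manifolds with boundary of higher genus and non-symmetric Alexander ideals go back to Kinoshita \cite{Ki}.

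In Section \ref{sec2} we estimate $g(F)+\tp(F)$ by $e(P(F))$. In Section \ref{sec3} we construct stably ribbon surface-knots with prescribed peripheral groups from 3--manifolds with boundary. In Section \ref{sec4} we answer Problems \ref{1.1} and \ref{1.2} in the negative, with an example of every genus $g\geqq2$ (Theorem \ref{4.3}). In Section \ref{sec5} we show that every value from $0$ to $g-1$ is taken by $\st$ in genus $g$.

\section{Some properties of the peripheral group}\label{sec2}

We use the following case of Boyle's classification of 1--handles \cite{Bo}. It reflects the fact that homotopic systems of arcs in a 4--manifold are isotopic.

\begin{Lemma}\label{2.1}
Let $h_1,\dots,h_m$ be disjoint 1--handles on a surface-knot $F$. If the core of each $h_j$ is homotopic in $E$, relative to its endpoints, to a path in $\partial E$, then surgery along these handles gives $F\#T_m$.
\end{Lemma}

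\begin{Lemma}\label{2.2}
We have $P(F_1\#F_2)\cong P(F_1)*P(F_2)$. In particular $P(F\#T_k)\cong P(F)$.
\end{Lemma}

\begin{proof}
The group $G(F_1\#F_2)$ is the amalgam of $G(F_1)$ and $G(F_2)$ over $\langle\mu\rangle$. Each $G(F_i)$ is the semidirect product of its commutator subgroup with $\langle\mu\rangle$. Hence the commutator subgroup of the amalgam is the free product of the two commutator subgroups. In it, $P(F_1\#F_2)$ is the subgroup generated by $P(F_1)$ and $P(F_2)$. Finally $P(T_k)=1$, since $G(T_k)\cong\Z$.
\end{proof}

The next estimate plays the role of \cite[Lemma 3.1]{Ka}.

\begin{Lemma}\label{2.3}
For every surface-knot $F$ we have
\[g(F)+\tp(F)\geqq e(P(F)).\]
In particular, $g(F)\geqq e(P(F))$ if $F$ is ribbon.
\end{Lemma}

\begin{proof}
Place $F$ in $\R^3\times\R$ so that its projection to $\R^3$ is generic with $n=\tp(F)$ triple points. Let $C\subset F$ be the lower decker set, that is, the closure of the set of points which lie below another point of $F$. It is an immersed compact 1--manifold. Its endpoints lie over the branch points, and its only singularities are $n$ transverse double points, the lowest preimages of the triple points. A loop in $F\setminus C$, pushed slightly upwards, can be raised above all of $F$ without meeting $F$. So it is trivial in $P(F)$.

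Smooth the double points of $C$ in any way, obtaining an embedded 1--manifold $C'$. Up to isotopy, $F\setminus C'$ is $F\setminus C$ with $n$ bands attached. If a component $Y$ of $F\setminus C'$ contains $n_Y$ of the bands, then $\pi_1(Y)$ is generated by conjugates of loops in $F\setminus C$ and at most $n_Y$ other loops. Thus its image in $P(F)$ is generated by $n_Y$ elements. Now discard the arc components of $C'$. This does not change these images, because loops can be pushed off an embedded arc.

Let $\Gamma$ be the graph dual to the remaining circles of $C'$. The group $\pi_1(F)$ is generated by one conjugate of each $\pi_1(Y)$ and $b_1(\Gamma)$ other loops. Hence $e(P(F))\leqq n+b_1(\Gamma)$. The natural map $F\to\Gamma$ is onto on fundamental groups. So $H^1(\Gamma;\Q)$ is a subspace of $H^1(F;\Q)$ on which the cup product vanishes, and $b_1(\Gamma)\leqq g(F)$.
\end{proof}

\section{Realizing peripheral groups by stably ribbon surface-knots}\label{sec3}

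Let $\gamma$ be a finite union of disjoint loops in an oriented 4--manifold $X$. A \emph{small link} for $\gamma$ is the boundary of a disjoint union of small 3--balls, each of which either misses $\gamma$ or meets it transversely in one interior point.

\begin{Lemma}\label{3.1}
Let $R\subset X\setminus\gamma$ be a surface which bounds a disjoint union of handlebodies (possibly 3--balls) in $X$. Then $R$ is isotopic in $X\setminus\gamma$ to a surface obtained from a small link for $\gamma$ by surgery along 1--handles missing $\gamma$.
\end{Lemma}

\begin{proof}
Make the handlebodies transverse to $\gamma$. Choose a small ball in them around each intersection point, and one more ball in each handlebody. Keeping these balls fixed, shrink the handlebodies within themselves to the union of the balls and some thin 1--handles.
\end{proof}

Let $X_n$ be the connected sum of $n$ copies of $S^1\times S^3$, with $X_0=S^4$. Let $x_1,\dots,x_n$ be the standard generators of $\pi_1(X_n)$. We say that disjoint loops $\gamma_1,\dots,\gamma_n$ in $X_n$ are \emph{triangular} if each $\gamma_i$ becomes a conjugate of $x_i^{\pm1}$ when $x_1,\dots,x_{i-1}$ are set equal to $1$.

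\begin{Lemma}\label{3.2}
Surgery on $X_n$ along triangular loops, with any framings, gives $S^4$. Every small link for these loops becomes ribbon in this $S^4$.
\end{Lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Homotopic loops in a 4--manifold are isotopic, so we may assume that $\gamma_1$ is $S^1\times\{\ast\}$ in the first summand. Surgery on it with either framing gives $X_{n-1}$, in which $\gamma_2,\dots,\gamma_n$ are triangular.

Let $L$ be a small link. A component of $L$ which links $\gamma_1$ may be taken to bound a small ball around $\ast$ in a fiber $\{\theta\}\times S^3$. The complementary ball in this fiber misses $\gamma_1$, so it survives the surgery. We may take these fibers to be distinct, and disjoint from the summing region and from the small balls bounded by the other components. Thus $L$ bounds disjoint 3--balls in $X_{n-1}$.

By Lemma \ref{3.1}, $L$ is obtained from a small link $L'$ for $\gamma_2\cup\dots\cup\gamma_n$ by surgery along 1--handles missing these loops. By induction $L'$ becomes ribbon in $S^4$. Surgery along 1--handles preserves ribbonness, so $L$ also becomes ribbon.
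\end{proof}

The following theorem is our substitute for Yajima's construction.

\begin{Theorem}\label{3.3}
Let $g\geqq1$ and $m\geqq0$. Let $H$ be a handlebody of genus $g+m$ whose fundamental group is free on $w,y_1,\dots,y_m,z_1,\dots,z_{g-1}$. Let $V$ be the 3--manifold obtained from $H$ by attaching 2--handles along disjoint simple closed curves $r_1,\dots,r_m$ in $\partial H$. Let $\rho_1,\dots,\rho_{g-1}$ be elements of $\pi=\pi_1(V)$, and let $P$ be the quotient of $\pi$ by their normal closure. Assume the following.
\begin{enumerate}
\item When $w$ is set equal to $1$, each $r_j$ becomes a conjugate of $y_j^{\pm1}$.
\item In the free group $\pi/\langle\!\langle w\rangle\!\rangle$ on $z_1,\dots,z_{g-1}$, each $\rho_i$ becomes $z_i$.
\item The homomorphism $\pi_1(\partial V)\to P$ is onto.
\end{enumerate}
Then there is a surface-knot $F$ of genus $g$ such that $P(F)\cong P$ and $F\#T_m$ is ribbon.
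\end{Theorem}

\begin{proof}
By (1) the curves $r_j$ are linearly independent in $H_1(H)$, so $\partial V$ is connected of genus $g$. By (1) and (2), $H_1(P)$ is infinite cyclic and generated by $w$. The proof has three steps.

\medskip
\emph{Step 1. Constructing $F$.}
Let
\[X=\partial(V\times D^2)\,\#\,(S^1\times S^3),\qquad F=\partial V\times\{0\}\subset X,\]
where the sum is taken in $\operatorname{int}V\times S^1$, away from $V\times\{1\}$. The exterior of $F$ in $X$ is $(V\times S^1)\#(S^1\times S^3)$, with fundamental group $(\pi\times\langle\mu\rangle)*\langle c\rangle$. Put $b=\mu c$ and $\ell=(\mu b\mu)^2\mu^{-6}$. Let $\gamma$ be a union of disjoint loops in this exterior representing
\[\alpha=\mu b\mu\,(b\mu b)^{-1},\qquad \beta=w\ell^{-1},\qquad \rho_1,\ \dots,\ \rho_{g-1}.\]

The 5--manifold $V\times D^2$ is $H\times D^2$ with $m$ 2--handles attached. Hence $X$ is obtained from $X_n$, where $n=g+m+1$, by surgery along loops representing $r_1,\dots,r_m$. Here $\pi_1(X_n)$ is free on
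\[c,\ w,\ y_1,\dots,y_m,\ z_1,\dots,z_{g-1}.\]
In $\pi_1(X)$ we have $\mu=1$, so that $\alpha=c^{-1}$ and $\beta=wc^{-2}$. Thus an ambient isotopy of $X$ carries $\gamma$ to loops in $X_n$, away from the loops $r_j$, which represent $c^{-1}$, $wc^{-2}$ and words for the $\rho_i$. By (1) and (2) the system
\[\alpha,\ \beta,\ r_1,\dots,r_m,\ \rho_1,\dots,\rho_{g-1}\]
is then triangular. Lemma \ref{3.2} shows that surgery on $X$ along $\gamma$ gives $S^4$, and that every small link for $\gamma$ becomes ribbon. From now on we regard $F$ as a surface-knot in this $S^4$.

\medskip
\emph{Step 2. Computing $P(F)$.}
The group $K=\langle\mu,b\mid\mu b\mu=b\mu b\rangle$ is the trefoil group, and $\mu,\ell$ are a meridian and a longitude in it. So they generate a subgroup $\Z^2$. The elements $\mu,w$ also generate a subgroup $\Z^2$ of $P\times\langle\mu\rangle$, since $w$ has infinite order in $P$. Therefore $G(F)$ is the amalgam
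\[G(F)=(P\times\langle\mu\rangle)*_{\Z^2}K,\]
in which $w$ is identified with $\ell$. In particular $P\times\langle\mu\rangle$ embeds in $G(F)$. The boundary of the exterior is $\partial V\times S^1$, so (3) gives $P^+(F)=P\times\langle\mu\rangle$. Hence $P(F)\cong P$.

\medskip
\emph{Step 3. Adding the handles.}
The surface $F$ bounds in $X$ the copy
\[V_1=(V\times\{1\})\cup(\partial V\times[0,1])\]
of $V$. The $m$ 2--handles of $V_1$, viewed from $\partial V_1$, are 1--handles $h_1,\dots,h_m$ on $F$. Their cores are arcs, so by general position and thinning we may assume that the $h_j$ miss $\gamma$. Let $R$ be the result of surgery on $F$ along them.

The surface $R$ bounds a copy of $H$ in $X$. By Lemma \ref{3.1} it is obtained from a small link for $\gamma$ by surgery along 1--handles missing $\gamma$. By Step 1, $R$ is therefore ribbon in $S^4$.

On the other hand, the core of $h_j$ meets the exterior of $F$ in an arc in $V\times\{1\}$. Closed up by a path in $\partial V\times\{1\}$, it represents an element in the image of $\pi$ in $G(F)$. By Step 2 this image lies in $P^+(F)$. So the core is homotopic into $\partial E$ relative to its endpoints, and $R=F\#T_m$ by Lemma \ref{2.1}.
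\end{proof}

\begin{Example}\label{3.4}
For $g=1$ and $m=0$ the manifold $V$ is a solid torus. We obtain a ribbon torus $F_0$ with $P(F_0)\cong\Z$.
\end{Example}

\section{Stably ribbon surface-knots which are not ribbon}\label{sec4}

In this section $g\geqq2$ and $m=g-1$. We apply Theorem \ref{3.3} to the words
\[r_j=(wy_jw^{-1})\,y_j^{-1}\,(z_jy_j^{-1}z_j^{-1})\qquad(j=1,\dots,m).\]
They satisfy condition (1) of that theorem. They are chosen so that, when all $y_j$ and $z_j$ are sent to $1$ and $w$ is sent to $t$, the only non-zero Fox derivative of $r_j$ is $\partial r_j/\partial y_j=t-2$.

\begin{Lemma}\label{4.1}
The words $r_1,\dots,r_m$ and $w$ are represented, up to conjugation, by disjoint simple closed curves in the boundary of a handlebody $H$ of genus $2m+1$.
\end{Lemma}

\begin{proof}
Let $U_0,U_1,\dots,U_m$ be solid tori with cores $w,y_1,\dots,y_m$. Take disjoint longitudes $\sigma_0,\dots,\sigma_m$ on $\partial U_0$. For $j\geqq1$ take disjoint longitudes $C_j,C'_j,C''_j$ on $\partial U_j$, and let $A_j$ be the annulus between $C_j$ and $C'_j$ which misses $C''_j$. Orient $C_j$ and $C''_j$ to represent $y_j^{-1}$, and $C'_j$ to represent $y_j$. Then $C_j$ and $C'_j$ are oriented as the boundary of $A_j$.

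Glue $U_j$ to $U_0$ by identifying a small disk in $A_j$ with a small disk centered on $\sigma_j$. Attach to $U_j$ a 1--handle, representing $z_j$, with one foot in $A_j$ and the other next to $C''_j$. Let $H$ be the resulting handlebody.

Join $C_j$ to $C'_j$ by a band in $\partial H$ which starts in $A_j$, runs once along $\sigma_j$ and returns to $A_j$. Join $C_j$ to $C''_j$ by a second band running over the 1--handle. The first band sum respects the orientations. So does the second, if the foot is placed on the appropriate side of $C''_j$. With the two bands attached to $C_j$ in the appropriate order, the result is a simple closed curve representing $r_j$. These curves are disjoint from each other and from $\sigma_0$, which represents $w$.
\end{proof}

Let $V$ be obtained from $H$ by attaching 2--handles along $r_1,\dots,r_m$. Let $\pi=\pi_1(V)$, and let $B\subset\pi$ be the image of $\pi_1(\partial V)$. Since $\sigma_0\subset\partial V$, the subgroup $B$ contains a conjugate $w'$ of $w$.

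We define two quotients of $\pi$. The first is
\[\psi\colon\pi\to\Phi=\pi/\langle\!\langle w\rangle\!\rangle,\]
where $\Phi$ is free on $z_1,\dots,z_m$. For the second, let $Q$ be the group of maps $v\mapsto av+v_0$ of $(\Z_5)^{2m}$, where $a\in\Z_5\setminus\{0\}$ and $v_0\in(\Z_5)^{2m}$. We call $a$ the \emph{multiplier} and $v_0$ the \emph{translation part}. Send $w$ to the map $v\mapsto2v$, and send the $y_j$ and $z_j$ to the translations by the $2m$ standard basis vectors. Each $r_j$ goes to the identity, because $2-1-1=0$. We obtain an epimorphism
\[\theta\colon\pi\to Q.\]
The translation subgroup of $Q$ is the $\Lambda$--module $(\Lambda/(5,t-2))^{2m}$. The next lemma is where we use that this module is not symmetric.

\begin{Lemma}\label{4.2}
The homomorphism $(\theta,\psi)\colon B\to Q\times\Phi$ is onto.
\end{Lemma}

\begin{proof}
\emph{We first show that $\theta(B)=Q$.}
For $a\neq0$ let $M_a$ be $\Z_5$, with $w$ acting as multiplication by $a$ and the $y_j,z_j$ acting trivially. The manifold $V$ is homotopy equivalent to the 2--complex of the presentation of $\pi$ with relators $r_j$. In this complex the coboundary of a 1--cochain $f$ with coefficients in $M_a$ is given by
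\[(\delta f)(r_j)=(a-2)f(y_j).\]
The dual module of $M_2$ is $M_3$, since $2\cdot3=1$ in $\Z_5$. For $a=3$ the map $\delta$ is onto, so $H^2(V;M_3)=0$. By Poincar\'e duality,
\[H^1(V,\partial V;M_2)\cong\operatorname{Hom}(H^2(V;M_3),\Z_5)=0.\]
Hence the restriction $H^1(V;M_2)\to H^1(\partial V;M_2)$ is injective.

Suppose that $\theta(B)\neq Q$. All four multipliers occur in $\theta(B)$, since $\theta(w')$ has multiplier $2$. So the translations in $\theta(B)$ form a proper subspace of $(\Z_5)^{2m}$. Choose a non-zero linear form $\lambda$ vanishing on this subspace. For $x\in\pi$ let $f(x)$ be the value of $\lambda$ on the translation part of $\theta(x)$. Then $f\colon\pi\to M_2$ is a crossed homomorphism. It is not principal, because it is non-zero on some $y_j$ or $z_j$, and these act trivially on $M_2$. But its restriction to $B$ factors through the group of multipliers. That group has order $4$, which is prime to $5$, so the restriction is principal. This contradicts the injectivity above.

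\smallskip
\emph{Next we show that $\psi(B)=\Phi$.}
Attach a 2--handle to $V$ along $\sigma_0$, and call the result $V'$. Then $\pi_1(V')=\Phi$ is free of rank $m$. The curve $\sigma_0$ is non-zero in $H_1(V)$, so it does not separate $\partial V$. Thus $\partial V'$ is connected of genus $m$. A compact orientable 3--manifold with free fundamental group is a connected sum of handlebodies, copies of $S^1\times S^2$ and homotopy spheres (see \cite[Theorem 5.2]{He}). In $V'$ there is one handlebody summand, of genus $m$, and it accounts for the whole rank of $\Phi$. So $\pi_1(\partial V')\to\Phi$ is onto. Every loop in $\partial V'$ can be pushed into $\partial V$, whence $\psi(B)=\Phi$.

\smallskip
Finally, $\theta(B\cap\ker\psi)$ is a normal subgroup of $\theta(B)=Q$, and it contains $\theta(w')$. The commutators of $\theta(w')$ with translations give all translations, and its multiplier generates all multipliers. Hence $\theta(B\cap\ker\psi)=Q$. Together with $\psi(B)=\Phi$, this proves the lemma.
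\end{proof}

We can now prove our main theorem.

\begin{Theorem}\label{4.3}
For every $g\geqq2$ there is a surface-knot $F$ of genus $g$ with the following properties.
\begin{enumerate}
\item $F\#T_{g-1}$ is ribbon.
\item $e(P(F))=2g-1$.
\item $\tp(F\#T_k)\geqq g-1-k$ for every $k\geqq0$.
\end{enumerate}
In particular, $F$ is stably ribbon but not ribbon, and $\st(F)=g-1$.
\end{Theorem}

\begin{proof}
Turned upside down, the handle decomposition of $V$ builds it from a collar of $\partial V$ by attaching $m$ 1--handles, followed by handles of higher index. So $\pi$ is generated by $B$ and $m$ further elements $x_1,\dots,x_m$. By Lemma \ref{4.2} there are $b_j\in B$ with
\[\theta(b_j)=\theta(x_j),\qquad \psi(b_j)=z_j^{-1}\psi(x_j).\]
Put $\rho_j=x_jb_j^{-1}$, and let $P$ be the quotient of $\pi$ by the normal closure of $\rho_1,\dots,\rho_m$. Then $\psi(\rho_j)=z_j$. Also $B\to P$ is onto, because $x_j=b_j$ in $P$. So Theorem \ref{3.3} applies, and gives a surface-knot $F$ of genus $g$ with $P(F)\cong P$ and $F\#T_{g-1}$ ribbon. This is (1).

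Since $\theta(\rho_j)=1$, the group $P$ maps onto $Q$. Let $Q$ act on $\Z_5$ through the multiplier $a$. The $2m$ coordinates of the translation part and the function $a-1$ are $2m+1$ linearly independent crossed homomorphisms $Q\to\Z_5$. A crossed homomorphism is determined by its values on a generating set, so $e(Q)\geqq2m+1$. On the other hand $P$ is generated by $w$, the $y_j$ and the $z_j$. Thus $e(P)=2m+1=2g-1$, which is (2).

By Lemmas \ref{2.2} and \ref{2.3},
\[g+k+\tp(F\#T_k)\geqq e(P(F\#T_k))=2g-1,\]
which is (3). Hence $F\#T_k$ is not ribbon for $k<g-1$.
\end{proof}

Since $P(F)$ is a topological invariant, $F$ is not even topologically equivalent to a ribbon surface-knot. The following corollary answers Problems \ref{1.1} and \ref{1.2}.

\begin{Corollary}\label{4.4}
For every $n\geqq1$ there are orientable surface-knots $F$ and $F'$, both knotted, such that $F\#F'$ is ribbon, $F$ is not ribbon, and
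\[\tp(F)+\tp(F')-\tp(F\#F')\geqq n.\]
\end{Corollary}

\begin{proof}
Take $F$ from Theorem \ref{4.3} with $g=n+1$. Let $F'=T_n\#J$, where $J$ is any ribbon 2--knot with non-cyclic group. Then $F\#F'=(F\#T_n)\#J$ is ribbon. So $\tp(F\#F')=0$, while $\tp(F)\geqq n$.
\end{proof}

\begin{Example}\label{4.5}
For $g=2$ we have
\[\pi=\langle w,y,z\mid wyw^{-1}y^{-1}zy^{-1}z^{-1}\rangle,\]
and $Q=(\Z_5)^2\rtimes\Z_4$ has order $100$ and needs three generators. The peripheral group of the genus 2 surface-knot $F$ maps onto $Q$. So every generic projection of $F$ has a triple point. After one trivial 1--handle is added, $F$ becomes a ribbon surface-knot of genus 3, which has a projection without triple points.
\end{Example}

\section{A graded structure on stably ribbon surface-knots}\label{sec5}

Let $\mathcal R_g^k$ be the set of surface-knots $F$ of genus $g$ such that $F\#T_k$ is ribbon. Thus $\mathcal R_g^0$ is the set of ribbon surface-knots of genus $g$, and $\mathcal R_g^k\subset\mathcal R_g^{k+1}$.

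\begin{Theorem}\label{5.1}
For every $g\geqq2$ we have
\[\mathcal R_g^0\subsetneqq\mathcal R_g^1\subsetneqq\cdots\subsetneqq\mathcal R_g^{g-1}.\]
\end{Theorem}

\begin{proof}
Let $1\leqq k\leqq g-1$. Let $F$ be the connected sum of the surface-knot of genus $k+1$ in Theorem \ref{4.3} and $g-k-1$ copies of the ribbon torus $F_0$ in Example \ref{3.4}. Then $F\in\mathcal R_g^k$. By Lemma \ref{2.2} and Grushko's theorem,
\[e(P(F))=(2k+1)+(g-k-1)=g+k.\]
The surface-knot $F\#T_{k-1}$ has the same peripheral group and genus $g+k-1$. By Lemma \ref{2.3} it is not ribbon, so $F\notin\mathcal R_g^{k-1}$.
\end{proof}

Since $P(F)$ is a quotient of $\pi_1(F)$, we always have $e(P(F))\leqq2g(F)$. So Lemma \ref{2.3} can never give more than $\st(F)\geqq g(F)$, and Theorem \ref{4.3} comes within one of this limit. Our method gives no example of genus $0$ or $1$. In particular, it leaves open whether a stably ribbon 2--knot is ribbon, and whether the triple point number is additive on 2--knots.

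\end{document}
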